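\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{model}[thm]{Model}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ntr}{\mathop{\mathrm{tr}}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Universality of matrix superconcentration inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the spectral norm, at the Tracy-Widom scale, of random matrices with independent centered entries that are bounded or subgaussian. The variance pattern is arbitrary and the entries need not be symmetrically distributed. This proves the conjecture of Brailovskaya and van Handel that their small deviation inequality is universal. We obtain it from a stronger inequality that has the optimal Tracy-Widom constant $\frac23$ in the exponent and distinguishes the variance of an entry from its size. For bounded entries with symmetric laws, we also show that their extremum principle holds exactly. The proofs rest on unfolding the closed walks of the moment method.
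\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $n\times m$ random matrix with independent centered entries. We seek bounds on $\|X\|$ that hold in every dimension and for every pattern of variances, and that are nevertheless accurate at the scale of the fluctuations.

The benchmark is the matrix with i.i.d.\ standard Gaussian entries. When $n,m\to\infty$ proportionally, it satisfies \cite{Joh01}
\begin{equation}\label{eq:tw}
\PP\big[\|X\|>\sqrt n+\sqrt m+\tfrac12\big(\tfrac1{\sqrt n}+\tfrac1{\sqrt m}\big)^{1/3}s\big]\longrightarrow 1-F_1(s).
\end{equation}
Here $F_1$ is the Tracy-Widom distribution, for which $1-F_1(s)=e^{-(2/3+o(1))s^{3/2}}$ as $s\to\infty$. This limit does not depend on the Gaussian assumption \cite{PY14}.

Brailovskaya and van Handel discovered that an upper bound of this form survives for arbitrary variance patterns. Given numbers $b_{ij}\ge0$, not all zero, put
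\begin{equation}\label{eq:par}
\sigma_1^2:=\max_j\sum_i b_{ij}^2,\qquad
\sigma_2^2:=\max_i\sum_j b_{ij}^2,\qquad
v:=\max_{i,j}b_{ij}.
\end{equation}
Transposing if necessary, we always assume that $\sigma_1\le\sigma_2$.

\begin{thm}[{\cite[Theorem 1.4]{BvH24}}]\label{thm:old}
Let $X_{ij}=b_{ij}\xi_{ij}$, where the $\xi_{ij}$ are independent, have symmetric laws, and have even moments no larger than those of $N(0,1)$. Then for $0\le t\le\sigma_1^{1/3}\sigma_2v^{-4/3}$,
$$
\PP\big[\|X\|>\sigma_1+\sigma_2+v^{4/3}\sigma_1^{-1/3}t\big]\le C\,\frac{nv^2}{\sigma_1^2}\,e^{-ct^{3/2}}.
$$
\end{thm}

The proof goes through the Wick formula, and the resulting hypotheses exclude some of the most natural applications.

\begin{example}
A centered Bernoulli variable with small mean $\theta$ is not symmetric. Even a symmetric variable that equals $\pm1$ with total probability $\theta$, and vanishes otherwise, is covered only if $b_{ij}^2\ge c/\log(1/\theta)$, whereas its variance is $\theta$. Thus Theorem \ref{thm:old} cannot capture even the leading order of the norm of a sparse random graph.
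\end{example}

It was conjectured in \cite[\S1.2.3]{BvH24} that Theorem \ref{thm:old} holds for all bounded centered entries, with $b_{ij}^2=\mathrm{Var}(X_{ij})$ and with $v$ replaced by $\max_{i,j}\|X_{ij}\|_\infty$. The bounds available in that generality \cite{LVY18,BBK20} have error terms of order at least $\sqrt{\log n}\,\max_{i,j}\|X_{ij}\|_\infty$ outside the very sparse regime, and so do not see the Tracy-Widom scale. We prove the conjecture, and then sharpen it so that it matches \eqref{eq:tw} including the constants.

\subsection{Main results}

We work in the following setting.

\begin{model}\label{mod:rect}
$X$ is an $n\times m$ matrix with independent centered real entries. There are numbers $0\le b_{ij}\le\sigma_*$ such that
\begin{equation}\label{eq:hyp}
\EE|X_{ij}|^k\le b_{ij}^2\,(\sigma_*\sqrt k)^{k-2}\qquad\text{for all integers }k\ge2.
\end{equation}
The parameters $\sigma_1\le\sigma_2$ and $v$ are given by \eqref{eq:par}.
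\end{model}

Bounded entries satisfy \eqref{eq:hyp} with $b_{ij}^2=\mathrm{Var}(X_{ij})$ and $\sigma_*=\max_{i,j}\|X_{ij}\|_\infty$. The entries in Theorem \ref{thm:old} satisfy it with $\sigma_*=v$ (use Cauchy-Schwarz for odd $k$). If $X_{ij}=b_{ij}\xi_{ij}$ with $\xi_{ij}$ centered, subgaussian and of unit variance, it holds with $\sigma_*=Kv$, where $K$ depends only on the subgaussian constant.

\subsubsection{Small deviations}

Our first result contains the conjectured inequality.

\begin{thm}[Universality]\label{thm:main}
For $X$ as in Model \ref{mod:rect} and all $t\ge0$,
$$
\PP\big[\|X\|>\sigma_1+\sigma_2+\sigma_*^{4/3}\sigma_1^{-1/3}t\big]\le C\,\frac{n\sigma_*^2}{\sigma_1^2}\,e^{-ct^{3/2}}.
$$
Moreover, $\PP[\|X\|>\sigma_1+\sigma_2+\sigma_*t]\le Cn\,e^{-ct^2}$ for all $t\ge0$.
\end{thm}

\subsubsection{The optimal constant}

Theorem \ref{thm:main} is wasteful in two ways: its constants are unspecified, and the true Tracy-Widom scale is set by $v$, which may be much smaller than $\sigma_*$. The next result addresses both. Define
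$$
\tau:=\Big(\frac1{\sigma_1}+\frac1{\sigma_2}\Big)^{-1},\qquad
\rho:=\min\Big\{\frac{v^2}{\tau^2}+\frac{\sigma_*^3}{\tau^3},\,1\Big\},
$$
and note that $\sigma_1/2\le\tau\le\sigma_1$.

\begin{thm}[Optimal constant]\label{thm:sharp}
For $X$ as in Model \ref{mod:rect}, $0<\eps\le\frac12$, and $s\ge0$,
$$
\PP\bigg[\|X\|>\sigma_1+\sigma_2+\frac{v^{4/3}}{2\tau^{1/3}}\,s
+C_\eps\min\Big\{\frac{\sigma_*^2s^{3/2}}{\tau},\,\sigma_*s^{3/4}\Big\}\bigg]
\le C_\eps\,n\rho\,e^{-(\frac23-\eps)s^{3/2}}.
$$
\end{thm}

As in Bernstein's inequality, the main fluctuation term involves only the variances, while the size of the entries enters through a correction.

Consider, for example, i.i.d.\ centered subgaussian entries of unit variance, with $n\le m$. The correction is negligible for $s\ll n^{2/3}$, and we obtain
\begin{equation}\label{eq:iid}
\PP\big[\|X\|>\sqrt n+\sqrt m+\tfrac12\big(\tfrac1{\sqrt n}+\tfrac1{\sqrt m}\big)^{1/3}s\big]\le C'e^{-(\frac23-\eps)s^{3/2}}
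\end{equation}
for $0\le s\le c'n^{2/3}$. Here $C',c'$ depend only on $\eps$ and the subgaussian constant. By \eqref{eq:tw}, the constant $\frac23$ cannot be increased. Nor can the order $n^{2/3}$ of the range be increased in general: if $m=n$ and the entries have tails at least $e^{-\delta x^2}$ for large $x$, with $\delta$ small, then the event $|X_{11}|>3\sqrt n$ already violates \eqref{eq:iid} at $s=(2n)^{2/3}$.

\subsubsection{Extremum principle}

Theorem \ref{thm:old} was deduced in \cite{BvH24} from the fact that i.i.d.\ Gaussian matrices maximize all normalized moments. For symmetric laws, this remains true without any loss when the entries are only assumed to be bounded.

\begin{thm}[Extremum principle]\label{thm:ext}
Let $X$ be an $n\times m$ matrix whose entries are independent, have symmetric laws, and satisfy $|X_{ij}|\le1$. Let $d_1,d_2$ be positive integers such that $\sum_i\EE X_{ij}^2\le d_1$ for all $j$ and $\sum_j\EE X_{ij}^2\le d_2$ for all $i$. Then
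$$
\EE[\ntr(XX^*)^p]\le\EE[\ntr(YY^*)^p]\qquad\text{for all }p\in\mathbb N,
$$
where $Y$ is a $d_1\times d_2$ matrix with i.i.d.\ $N(0,1)$ entries. Consequently,
$$
\PP\big[\|X\|>\sqrt{d_1}+\sqrt{d_2}+t\big]\le2n\,e^{-t^2/2}\qquad\text{for all }t\ge0.
$$
\end{thm}

\subsubsection{Self-adjoint models and outline}

The tail bounds have self-adjoint counterparts, which we prove at the same time.

\begin{model}\label{mod:sym}
$X$ is an $n\times n$ real symmetric matrix whose entries on and above the diagonal are independent, centered, and satisfy \eqref{eq:hyp} with $b_{ij}=b_{ji}\le\sigma_*$. We write $\sigma:=\sigma_1=\sigma_2$, so that $\tau=\sigma/2$.
\end{model}

\begin{thm}\label{thm:sym}
For $X$ as in Model \ref{mod:sym}, Theorem \ref{thm:main} holds as stated. Moreover, for $0<\eps\le\frac12$ and $s\ge0$,
$$
\PP\bigg[\|X\|>2\sigma+\frac{v^{4/3}}{\sigma^{1/3}}\,s
+C_\eps\min\Big\{\frac{\sigma_*^2s^{3/2}}{\sigma},\,\sigma_*s^{3/4}\Big\}\bigg]
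\le C_\eps\,n\rho\,e^{-(\frac23-\eps)s^{3/2}}.
$$
\end{thm}

\begin{example}
Let $A$ be the adjacency matrix of a random graph on $n$ vertices whose edges are independent and have probabilities at most $d/n$, where $1\le d\le n$. We may take $b_{ij}^2=d/n$ and $\sigma_*=1$ for $X=A-\EE A$. Integrating the tail bound, and treating $d\le n^{2/3}$ and $d>n^{2/3}$ separately, gives
\begin{equation}\label{eq:graph}
\EE\|A-\EE A\|\le2\sqrt d+C\bigg(\frac{\sqrt d}{n^{2/3}}+\frac{\log(2+nd^{-3/2})}{\sqrt d}\bigg).
\end{equation}
For $d\ge n^{2/3}$ the error is at the Tracy-Widom scale, with no logarithm. For smaller $d$ it is $O(d^{-1/2}\log n)$, whereas the conjectured inequality would give $O(d^{-1/6}\log^{2/3}n)$. A term of order $d^{-1/2}$ is unavoidable \cite{LS18}.
\end{example}

In section \ref{sec:unfold} we bound the moments of $X$ by a sum over a restricted class of closed walks, which we call unfolded, and prove Theorem \ref{thm:ext}. These walks are counted in section \ref{sec:count}. Section \ref{sec:mom} turns the count into a moment estimate, and section \ref{sec:tail} deduces the tail bounds.

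\subsection{Discussion and open questions}

\subsubsection{Related work}

For i.i.d.\ entries with symmetric laws, the moment method reaches the Tracy-Widom scale \cite{Sos99,FS10}, and \cite{FS10} contains small deviation bounds with an unspecified constant in the exponent. Liu and Zou \cite{LZ25} prove edge universality and deviation bounds for symmetric laws and nonhomogeneous variances, assuming constant row sums and a mixing condition.

Without symmetry, P\'ech\'e and Soshnikov \cite{PS07} reached relative accuracy $n^{-6/11+\eps}$ by moments, in place of $n^{-2/3}$. Using resolvents, Erd\H{o}s and Xu \cite{EX23} obtained the Tracy-Widom upper tail for Wigner matrices in the range $s=O(\log^{2/3}n)$. Their result needs only finite moments and also gives the polynomial prefactor. To our knowledge, \eqref{eq:iid} and its Wigner analogue are new for general subgaussian laws beyond this range.

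Our proof borrows several ideas. Summing over the labelings of a walk along a spanning tree, and counting walks by comparison with a small i.i.d.\ matrix, come from \cite{BvH16,LVY18}. Removing trees and suppressing vertices of degree two is the reduction of \cite{Oko00,FS10}, also used in \cite{LZ25}. Trivalent graphs are counted by pairing half-edges as in \cite{Bol80}, and moments are converted to tail bounds as in \cite{Led07,BvH24}. What we add is the unfolding step, which replaces the Wick formula, and a count of unfolded walks that permits arbitrary edge multiplicities and keeps the sharp exponential constant.

\subsubsection{What remains open}

We do not know whether the symmetry assumption can be removed from Theorem \ref{thm:ext}. For general laws we prove instead a moment bound with the Gaussian exponential growth (Theorem \ref{thm:mom}). In particular, we do not identify the best constant in the second inequality of Theorem \ref{thm:main}. We also make no claim that the correction term in Theorem \ref{thm:sharp} is optimal for all $s$, and we expect that the logarithm in \eqref{eq:graph} can be removed when $d\ge C\log n$.

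\subsection{Notation}

The normalized trace is denoted by $\ntr$. The letters $C,c$ stand for positive universal constants, and $C_\eps,c_\eps$ for positive constants that depend only on $\eps$. Their values may change from line to line. We always take $0<\eps\le\frac12$.

\section{Unfolding}\label{sec:unfold}

We treat both models together. In Model \ref{mod:rect}, let
$$
H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},
$$
whose indices are the rows and the columns of $X$. In Model \ref{mod:sym}, let $H=X$ and regard every index as a row. Let $S_{ij}$ be the number $b^2$ attached to the entry $H_{ij}$, with $S_{ij}=0$ on the zero blocks. For a fixed row $o$, put
$$
M_p:=\EE[(H^{2p})_{oo}],\qquad\text{so that}\qquad\EE\|X\|^{2p}\le n\max_oM_p.
$$
Up to and including Proposition \ref{prop:small}, we only use that $\sigma_1\le\sigma_2$ are upper bounds for the quantities in \eqref{eq:par} (equal to each other in Model \ref{mod:sym}).

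\subsection{Unfolded shapes}

A \emph{walk} of even length $L$ is a sequence $w=(w_0,\ldots,w_L)$ with $w_L=w_0$. We call $w_0$ the \emph{root}, and each $t\in\mathbb Z/L\mathbb Z$ a \emph{visit} to $w_t$. The $t$th step traverses the edge $\{w_{t-1},w_t\}$, which may be a loop. The number of steps that traverse an edge $e$ is denoted by $k_e$.

A \emph{shape} is a walk with $k_e\ge2$ for all its edges, considered up to renaming the vertices. For a shape with $V$ vertices, define
\begin{gather*}
g:=\#\{\text{edges}\}-V+1,\qquad r:=\frac12\sum_e(k_e-2),\qquad\omega(w):=\prod_ek_e^{(k_e-2)/2},\\
\chi:=g+r=\tfrac12L-V+1.
\end{gather*}
Thus $g$ is the cycle rank of the graph of $w$, and $g,r$ are nonnegative integers.

\begin{defn}
The \emph{link} of a vertex $u$ is the multigraph whose points are the edges containing $u$, and in which each visit $t$ to $u$ joins the edge of step $t$ to the edge of step $t+1$ (modulo $L$). A shape is \emph{unfolded} if all its links are connected.
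\end{defn}

In Model \ref{mod:rect}, a shape is called \emph{admissible} if it is unfolded and bipartite. It then has $V_1$ row vertices, visited at even times, and $V_2$ column vertices, visited at odd times. In Model \ref{mod:sym} every unfolded shape is admissible, and we put $V_1=V$, $V_2=0$. In both cases let
$$
W(w):=v^{2g}\sigma_*^{2r}\,\omega(w)\,\sigma_1^{2(V_1-1)}\sigma_2^{2V_2}.
$$

\begin{lem}[Unfolding]\label{lem:unfold}
We have
\begin{equation}\label{eq:unfold}
M_p\le\sum_w\sum_\phi\prod_e\big|\EE[H_{\phi(e)}^{k_e}]\big|\le\sum_wW(w).
\end{equation}
Here $w$ ranges over admissible shapes of length $2p$, and $\phi$ over all maps from the vertices of $w$ to the indices of $H$ that send the root to $o$.
\end{lem}

\begin{proof}
Expand $M_p$ as a sum over closed walks from $o$. As the entries are independent and centered, only walks with all $k_e\ge2$ contribute.

Given such a walk, replace each vertex $u$ by one copy for each component of its link, and send each visit to $u$ to the copy that contains the edges of its two steps. All traversals of an edge $e$ then lift to the same edge, namely the one that joins the copies containing $e$. The lifted walk therefore has the same edge multiplicities, and its links are the components of the original links. So the original walk equals $\phi\circ w$ for an admissible shape $w$ and a map $\phi$ that is injective on edges. It contributes $\prod_e\EE[H_{\phi(e)}^{k_e}]$. Summing over all maps $\phi$ gives the first inequality.

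By \eqref{eq:hyp}, each product in \eqref{eq:unfold} is at most $\sigma_*^{2r}\omega(w)\prod_eS_{\phi(e)}$. Fix a spanning tree of $w$ and bound $S_{\phi(e)}\le v^2$ on the $g$ remaining edges. Summing over the labels from the leaves of the tree toward the root yields
\begin{equation}\label{eq:tree}
\sum_\phi\prod_eS_{\phi(e)}\le v^{2g}\sigma_1^{2(V_1-1)}\sigma_2^{2V_2},
\end{equation}
which proves the second inequality.
\end{proof}

The gain over the usual expansion is the restriction to unfolded shapes. For i.i.d.\ $d\times d$ matrices, the shapes obtained by gluing together two leaves of a tree have relative weight of order $p^2/d$, which is large at the relevant scale $p\asymp d^{2/3}$. Such shapes are not unfolded. Their walks are accounted for by the noninjective labelings of the tree itself.

\subsection{Extremum principle}

For even multiplicities, unfolded shapes embed into the pairings of the Wick formula.

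\begin{proof}[Proof of Theorem \ref{thm:ext}]
Take $S_{ij}=\EE H_{ij}^2\le1$. Odd moments vanish, and $\EE H_{ij}^k\le S_{ij}$ for even $k\ge2$. The first inequality of \eqref{eq:unfold} and the proof of \eqref{eq:tree} give
$$
M_p\le\sum_wd_1^{V_1-1}d_2^{V_2},
$$
where the sum is over admissible shapes of length $2p$ with all $k_e$ even.

Let $\alpha$ be the matching of the steps $1,\ldots,2p$ that joins cyclically consecutive steps meeting at an even time, and let $\beta$ be the corresponding matching for odd times. For a pairing $\pi$ of the steps, let $V_1(\pi)$ and $V_2(\pi)$ be the numbers of cycles of $\pi\cup\alpha$ and $\pi\cup\beta$. These cycles partition the visits, as each visit is a pair of $\alpha$ or $\beta$. The Wick formula states that
$$
\EE[\ntr(YY^*)^p]=\sum_\pi d_1^{V_1(\pi)-1}d_2^{V_2(\pi)}.
$$
It thus suffices to find for each $w$ a pairing whose cycles are exactly the sets of visits to the vertices of $w$. Such a pairing determines $w$.

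Among the pairings that only pair traversals of the same edge, choose $\pi$ with the fewest cycles. Each cycle consists of visits to a single vertex. Suppose some vertex $u$ carries more than one cycle. As its link is connected, there are pairs $\{a,b\},\{c,d\}\in\pi$ on a common edge $e\ni u$ that lie in different cycles at $u$. Replacing them by either $\{a,c\},\{b,d\}$ or $\{a,d\},\{b,c\}$ merges these cycles. At the other endpoint of $e$, either both replacements again merge two cycles, or the two pairs lie in one cycle and one of the replacements leaves it in one piece. This contradicts the choice of $\pi$ and proves the moment comparison.

The tail bound follows as in \cite{BvH24}. Recall that $\EE\|Y\|\le\sqrt{d_1}+\sqrt{d_2}$ \cite[Theorem 2.13]{DS01}. Expanding the hyperbolic cosine and using Gaussian concentration, we obtain for $t\ge0$
$$
\EE e^{t\|X\|}\le2n\,\EE[\ntr\cosh(t(XX^*)^{1/2})]\le2n\,\EE e^{t\|Y\|}\le2n\,e^{t(\sqrt{d_1}+\sqrt{d_2})+t^2/2}.
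$$
Now apply Markov's inequality.
\end{proof}

\section{Counting unfolded shapes}\label{sec:count}

This section is purely combinatorial. We reduce each unfolded shape to one of length $O(\chi)$, and then count the reduced shapes.

\subsection{Cores and kernels}

A \emph{leaf} is a vertex other than the root that is visited once. Its two steps traverse a single edge, which has $k_e=2$. Deleting these steps does not change $g,r,\omega$. It also keeps the shape unfolded, as it only suppresses a point of degree two in the link of the neighboring vertex.

By deleting leaves repeatedly we arrive at a \emph{core}, that is, an unfolded shape without leaves. If the core has length $L$, the original shape is recovered by inserting, at each of the times $0,\ldots,L$, the contour walk of a (possibly trivial) rooted plane tree on new vertices. A core with $\chi=0$ is a tree without leaves, so it has length zero. For the rest of this section we assume that $\chi\ge1$.

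An edge of a core is \emph{special} if it is a loop or if $k_e\ge3$. A vertex other than the root is \emph{smooth} if it is visited twice and lies on exactly two edges. All other vertices are \emph{nodes}. Neither edge at a smooth vertex is special, and because the link is connected, both visits pass from one edge to the other.

The edges that are not special thus split into \emph{chains}: paths, possibly closed, whose endpoints are nodes and whose interior vertices are smooth. The walk runs through each chain twice from end to end. Replacing every chain by a path with three edges gives a core with the same $g,r,\omega$, called the \emph{kernel}. A core is determined by its kernel and the lengths of its chains.

A node is \emph{regular} if it is not the root, lies on no special edge, and is visited three times. Its link is then a triangle. We attach the following numbers to a kernel:
\begin{itemize}
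\item $E$ is the number of chains;
\item $T$ and $U$ are the numbers of regular and irregular nodes;
\item $J$ is the number of chain ends at irregular nodes;
\item $L_*$ is the number of steps along special edges.
\end{itemize}
The kernel has length $6E+L_*$ and $2E+T+U$ vertices, so that
\begin{equation}\label{eq:euler}
2E=3T+J,\qquad\chi-1=E-T+\tfrac12L_*-U.
\end{equation}
The number of visits to irregular nodes is $B:=J+L_*$. In particular, $1\le U\le B$. Finally, define the \emph{defect}
$$
j:=3g+2r-1-E.
$$
The next lemma shows that the irregular part of a kernel is small unless $r$ or $j$ is large.

\begin{lem}\label{lem:defect}
We have $j\ge0$, $B\le7r+4j+1$, $E\le3\chi$, and $B\le10\chi$.
\end{lem}

\begin{proof}
Let $g_*\le g$ be the cycle rank of the graph formed by the special edges, and call its components clusters. As $k\le3(k-2)$ for $k\ge3$, and there are at most $g_*$ loops, we have $L_*\le6r+2g_*$.

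A cluster without loops contributes at least $1$ to $r$. Indeed, it would otherwise be a single edge with $k_e=3$, and an odd number of steps would be incident to each endpoint. A cluster with a loop contributes at least $1$ to $g_*$. The number $h$ of clusters that do not contain the root is therefore at most $r+g_*$.

If $E=0$, then $J=0$ and $j\ge g=g_*$, and the first two claims follow. If $E\ge1$, contract each cluster to a point and regard each chain as one edge. This gives a connected multigraph with $E$ edges and $E-(g-g_*)+1$ vertices. The root and the $h$ contracted clusters have degree at least $1$. All other vertices have degree at least $3$, as they are neither leaves nor smooth. Let $\Delta\ge0$ be the total excess of the degrees over these lower bounds. Summing the degrees gives $E=3(g-g_*)+2h-1-\Delta$, so that
$$
j=3g_*+2(r-h)+\Delta\ge g_*+\Delta\ge0.
$$
Moreover $J\le h+1+4\Delta$, whence $B\le7r+3g_*+4\Delta+1\le7r+4j+1$.

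The last two claims follow from $J\le2E\le6g+4r$ and $L_*\le6r+2g$.
\end{proof}

\subsection{A crude count}

The irregular part will be handled by the following estimate. It applies to all shapes, and follows from the comparison device of \cite{BvH16,LVY18}.

\begin{lem}\label{lem:crude}
The sum of $\omega(w)$ over all shapes of length $L\ge2$ with $V$ vertices is at most $C^LL^{L/2-V+1}$.
\end{lem}

\begin{proof}
Let $\eta=\zeta|G|$, where $G\sim N(0,1)$ and $\zeta$ is independent of $G$ and takes the values $2,-1$ with probabilities $\frac13,\frac23$. Then $\eta$ is centered and subgaussian, and $\EE\eta^k\ge\EE|G|^k\ge(ck)^{k/2}$ for all $k\ge2$.

Let $Z$ be the $L\times L$ symmetric matrix whose entries on and above the diagonal are independent copies of $\eta$. The standard net argument \cite[Corollary 4.4.8]{Ver18} gives $\PP[\|Z\|>C(\sqrt L+t)]\le4e^{-t^2}$ for $t\ge0$, so $\EE\|Z\|^L\le(C\sqrt L)^L$.

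On the other hand, all terms in the expansion of $\EE(Z^L)_{11}$ are nonnegative. As $V\le L/2+1$, each shape under consideration has at least $(L/2)^{V-1}$ injective labelings with root $1$. Each labeling contributes at least $c^L\omega(w)$. Hence
$$
c^L(L/2)^{V-1}\sum_w\omega(w)\le(C\sqrt L)^L.\qedhere
$$
\end{proof}

\subsection{A sharp count}

Let $\mathcal K(g,r,j)$ be the sum of $\omega(w)$ over all kernels with parameters $g,r,j$. The constant $12$ below is the source of the constant $\frac23$ in Theorem \ref{thm:sharp}.

\begin{prop}\label{prop:kernel}
For $\chi=g+r\ge1$, we have
$$
\mathcal K(g,r,j)\le C_\eps^{1+r+j}e^{\eps\chi}\Big(\frac{12\chi}{e}\Big)^{\chi}.
$$
\end{prop}

\begin{proof}
Write $A=12\chi/e$. By Lemma \ref{lem:defect}, there are at most $(7r+4j+2)^3$ possible values of $(U,J,L_*)$, and these determine $T$. Fix such values, and let $\mathcal K$ be the corresponding part of the sum. It suffices to show that $\mathcal K\le C_\eps^Be^{\eps\chi}A^\chi$.

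If $E=0$, the kernel has length $B$ and $\chi\le B\le10\chi$. Lemma \ref{lem:crude} then gives $\mathcal K\le C^BB^\chi\le C^BA^\chi$. We may therefore assume that $E\ge1$, and hence that $J\ge1$.

Delete the middle edge of every chain, and call the $2E$ smooth vertices \emph{legs}. The graph falls apart into $T$ tripods, each formed by a regular node and three legs, and a remainder that contains the irregular nodes and $J$ legs. The walk falls apart into segments, and each leg carries two loose ends of segments. A tripod contains one segment between each two of its legs. The remainder contains $J$ segments, one of which includes the visit at time $0$.

Number the tripods, number the legs of each tripod, and choose a cyclic order of the $J$ segments of the remainder. There are $T!\,6^T(J-1)!$ such choices. Concatenate the $J$ segments in the chosen order, keeping their directions and passing through a new vertex $\ast$ between consecutive segments. Starting at the original time $0$, this defines a shape $w'$ of length $L'=L_*+4J$ with $U+J+1$ vertices and $\omega(w')=\omega(w)$.

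Now record the following data:
\begin{itemize}
\item the shape $w'$, and which of its vertices is $\ast$;
\item the pairing of the $2E$ legs by the deleted edges;
\item for each pair of legs, which of the two ways of joining their loose ends is used.
\end{itemize}
Here the legs and loose ends of the remainder are labeled by their positions in $w'$, and those of the tripods by the numbering. From these data we can reassemble the kernel together with all the choices that were made. Lemma \ref{lem:crude} therefore gives
$$
\mathcal K\le\frac{L'\,C^{L'}(L')^{J+\nu}}{(J-1)!}\cdot\frac{(2E-1)!!\,2^E}{T!\,6^T},\qquad\nu:=\tfrac12L_*-U.
$$

As $B\le L'\le4B$ and $(L')^J/J!\le e^{L'}$, the first factor is at most $C^B(L')^\nu$. For the second we use $(2E-1)!!\le2(2E/e)^E$ and $T!\ge(T/e)^T$. By \eqref{eq:euler} and $E\le3\chi$, it is at most
$$
2\Big(\frac{4E}{e}\Big)^{E-T}\Big(1+\frac{J}{3T}\Big)^{T}\le2e^{J/3}A^{E-T},
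$$
where the $T$th power is read as $1$ if $T=0$. Since $E-T+\nu=\chi-1$, we have shown that
$$
\mathcal K\le C^BA^{\chi}(L'/A)^\nu.
$$

Note that $|\nu|\le B$. If $\nu\ge0$, then $(L'/A)^\nu\le C^B$ because $L'\le40\chi$. If $\nu<0$, the inequality $x\le e^x$ with $x=\eps A/(5B)$ gives
$$
(L'/A)^\nu\le\max\{1,A/B\}^B\le(5/\eps)^Be^{\eps A/5}\le(5/\eps)^Be^{\eps\chi}.\qedhere
$$
\end{proof}

\section{Moment estimates}\label{sec:mom}

From now on we write
$$
\lambda:=\sigma_1+\sigma_2,\qquad\gamma:=\frac\tau\lambda\le\frac14,\qquad D:=\frac{\tau^2}{\sigma_*^2},\qquad
N:=\begin{cases}\tau^2/v^2&\text{in Model \ref{mod:rect}},\\ \tau^2/(2v^2)&\text{in Model \ref{mod:sym}}.\end{cases}
$$
Note that $D\le2N$. The following bound has the same form as the Wishart moment estimates of \cite[\S5]{BvH24}, but with the sharp constant in the exponent.

\begin{thm}\label{thm:mom}
Let $p\in\mathbb N$ and $q:=\gamma p$. If $q\le c_\eps D$, then
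$$
M_p\le C_\eps\,\frac{\lambda^{2p}}{q^{3/2}}\exp\Big((1+\eps)\frac{q^3}{3N^2}\Big).
$$
\end{thm}

We first bound the generating function of the admissible shapes with given $g,r$, and then extract its coefficients.

\subsection{Generating functions}

Let $F_{g,r}(x)$ be the sum of $W(w)x^{L/2}$ over all admissible shapes with parameters $g,r$, where $L$ is the length of $w$.

Let $R(x)$ and $Q(x)$ be the generating functions of plane trees rooted at a row and at a column, respectively. Here each row other than the root has weight $\sigma_1^2x$, and each column other than the root has weight $\sigma_2^2x$. (In Model \ref{mod:sym} the distinction is immaterial and $R=Q$.) Removing the first subtree of the root shows that
\begin{equation}\label{eq:RQ}
R=1+\sigma_2^2xRQ,\qquad Q=1+\sigma_1^2xRQ.
\end{equation}
We parametrize $x\in(0,\lambda^{-2}]$ by $y\in(0,1]$ through
\begin{equation}\label{eq:xy}
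\frac1{\lambda^2x}=1+\gamma\,\frac{(1-y)^2}{y}.
\end{equation}
The solutions of \eqref{eq:RQ} are then $(1+y\sigma_2/\sigma_1,\,1+y\sigma_1/\sigma_2)$ and the same pair with $1/y$ in place of $y$. By induction on the height of the trees, the series converge to the smaller solution. Thus
\begin{equation}\label{eq:R}
xRQ=\frac{y}{\sigma_1\sigma_2},\qquad R=1+\frac{\sigma_2}{\sigma_1}\,y\le\frac1\gamma.
\end{equation}

\begin{lem}\label{lem:gf}
There is a constant $K_\eps\ge1$ such that for $\chi=g+r\ge1$ and $0<y<1$,
$$
F_{g,r}(x)\le\frac{e^{\eps\chi}y^\chi}{\gamma N^gD^r}\Big(\frac{12\chi}{e}\Big)^\chi\sum_{j=0}^{3g+2r-1}\frac{K_\eps^{1+r+j}}{(1-y^2)^{3g+2r-1-j}}.
$$
\end{lem}

\begin{proof}
Inserting trees in all possible ways into a core $w$ of length $L$ multiplies its weight by $R^{L/2+1}Q^{L/2}$. By \eqref{eq:R},
\begin{equation}\label{eq:cores}
F_{g,r}(x)\le\frac1\gamma\sum_{\text{cores}}W(w)\Big(\frac y{\sigma_1\sigma_2}\Big)^{L/2},
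\end{equation}
where the sum is over admissible cores with parameters $g,r$. We first sum over the cores with a given kernel. If the chains have lengths $\ell_1,\ldots,\ell_E$, then $L/2=L_*/2+\sum_i\ell_i$. Note also that $E+L_*/2\ge\chi$ by \eqref{eq:euler}.

In Model \ref{mod:rect}, let $n_u$ be the number of visits to a vertex $u$. The columns receive $L/2$ visits in total, so
$$
\frac{\sigma_1^{2(V_1-1)}\sigma_2^{2V_2}}{(\sigma_1\sigma_2)^{L/2}}=\sigma_1^{-2\chi}\prod_{\text{columns }u}\Big(\frac{\sigma_1}{\sigma_2}\Big)^{n_u-2}.
$$
Every column has $n_u\ge2$, and smooth vertices contribute a factor $1$. Sum over the ways of declaring each node other than the root to be a row or a column. An irregular node gives a factor at most $2$, and a regular node gives $1+\sigma_1/\sigma_2=\sigma_1/\tau$. As $T\le2\chi$, the total is at most $2^U\tau^{-2\chi}$.

Once the types of the nodes are fixed, so is the parity of each $\ell_i$. The sum of $y^{\ell_i}$ over $\ell_i\ge1$ of a given parity is at most $y/(1-y^2)$. The given kernel therefore contributes at most
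\begin{equation}\label{eq:onekernel}
2^U\omega(w)\,N^{-g}D^{-r}\,y^\chi(1-y^2)^{-E}
\end{equation}
to the sum in \eqref{eq:cores}.

In Model \ref{mod:sym}, the powers of $\sigma$ combine to $\sigma^{-2\chi}=4^{-\chi}\tau^{-2\chi}$, and each chain contributes at most $y/(1-y)\le2y/(1-y^2)$. As $2^E4^{-\chi}\le2^g$, the bound \eqref{eq:onekernel} holds here too, by the definition of $N$.

Finally, $U\le7r+4j+1$ and $E=3g+2r-1-j$. Summing \eqref{eq:onekernel} over kernels using Proposition \ref{prop:kernel} completes the proof.
\end{proof}

\subsection{Extracting coefficients}

To retain the factor $q^{-3/2}$, we average over nearby moments.

\begin{proof}[Proof of Theorem \ref{thm:mom}]
Let $I$ be the set of integers $k$ with $|k-p|\le\eps p$. It is symmetric about $p$ and has at least $\eps p$ elements. The sequence $k\mapsto\lambda^{-2k}M_k$ is convex, being the moment sequence of a measure on $[0,\infty)$. Lemma \ref{lem:unfold} therefore gives
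\begin{equation}\label{eq:window}
\lambda^{-2p}M_p\le\frac1{\eps p}\sum_{g,r\ge0}\Sigma_{g,r},\qquad
\Sigma_{g,r}:=\sum_{k\in I}\lambda^{-2k}[x^k]F_{g,r}(x).
\end{equation}

\emph{Trees.} The coefficients of $F_{0,0}$ are at most those of $R$. Choose $y$ with $(1-y)^2/y=1/q$, so that $\lambda^2x=(1+1/p)^{-1}$ by \eqref{eq:xy}. Then $(\lambda^2x)^k\le2^{-1/2}$ for $k\in I$, and \eqref{eq:R} yields
$$
(1-2^{-1/2})\,\Sigma_{0,0}\le R(\lambda^{-2})-R(x)=\frac{\sigma_2}{\sigma_1}(1-y)\le\frac1{\gamma\sqrt q}.
$$

For $\chi\ge1$, we instead choose $y$ with
$$
\frac{(1-y)^2}{y}=\delta^2,\qquad\delta^2:=\frac{3\chi}{2q}.
$$
By \eqref{eq:xy}, we then have
\begin{equation}\label{eq:coef}
\Sigma_{g,r}\le(\lambda^2x)^{-(1+\eps)p}F_{g,r}(x)\le e^{\frac32(1+\eps)\chi}F_{g,r}(x).
\end{equation}
Note that $1-y^2=(1+y)\sqrt y\,\delta$ and $1-y\le\delta$. We can thus fix $0<\delta_\eps\le1/(4K_\eps)$, depending only on $\eps$, such that $2e^{-\eps}\delta\le1-y^2\le2\delta$ whenever $\delta\le\delta_\eps$.

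\emph{The case $\delta\le\delta_\eps$.} The terms of the sum in Lemma \ref{lem:gf} decrease by a factor of at least $2$ at each step. Using $y\le1$ and $(2\delta)^2=6\chi/q$, we obtain from \eqref{eq:coef}
\begin{align*}
\Sigma_{g,r}&\le\frac{2K_\eps^{1+r}e^{6\eps\chi}}{\gamma N^gD^r}\,(12\sqrt e\,\chi)^\chi\Big(\frac q{6\chi}\Big)^{\chi+(g-1)/2}\\
&=\frac{2K_\eps^{1+r}e^{6\eps\chi}\sqrt{6\chi}}{\gamma\sqrt q}\Big(\frac{2\sqrt e\,q}{D}\Big)^r\Big(\frac{2e\,q^3}{3N^2\chi}\Big)^{g/2}.
\end{align*}
Put $\Lambda:=2e^{16\eps}q^3/(3N^2)$. We have $\sqrt\chi\le C_\eps e^{\eps\chi}$, $\chi\ge g$, and $(e\Lambda/g)^g\le e^\Lambda$ (the left side being $1$ for $g=0$). Hence
$$
\Sigma_{g,r}\le\frac{C_\eps}{\gamma\sqrt q}\Big(\frac{C_\eps q}{D}\Big)^re^{-\eps g}e^{\Lambda/2}.
$$

\emph{The case $\delta>\delta_\eps$.} Now $1-y^2$ is bounded below by a positive constant that depends only on $\eps$, while $y\le\delta^{-2}\le q/\chi$. As $j\le3\chi$, Lemma \ref{lem:gf} and \eqref{eq:coef} give
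$$
\Sigma_{g,r}\le\frac{C_\eps^\chi}{\gamma}\Big(\frac qN\Big)^g\Big(\frac qD\Big)^r\le\frac1{\gamma\sqrt q}\Big(\frac{C_\eps q}{D}\Big)^{g+r}.
$$
In the last step we used $D\le2N$ and $1\le\delta/\delta_\eps\le C_\eps\sqrt{\chi/q}$.

If $q\le c_\eps D$ with $c_\eps$ small enough, the bounds of both cases are summable over $g,r$. Substituting them in \eqref{eq:window} and using $\gamma p=q$ gives $\lambda^{-2p}M_p\le C_\eps q^{-3/2}e^{\Lambda/2}$. It remains to replace $\eps$ by $\eps/32$.
\end{proof}

\section{Tail bounds}\label{sec:tail}

Throughout this section, $X$ is as in Model \ref{mod:rect} or Model \ref{mod:sym}.

\subsection{Small deviations}

We begin with the range in which Theorem \ref{thm:mom} applies directly.

\begin{prop}\label{prop:small}
There is a constant $0<a_\eps\le1$ such that for $1\le s^{3/2}\le a_\eps D$,
$$
\PP\Big[\|X\|>\lambda+(1+\eps)^2\frac{\tau s}{2N^{2/3}}+C_\eps\frac{\sigma_*^2s^{3/2}}\tau\Big]\le C_\eps\,n\rho\,e^{-(\frac23-\eps)s^{3/2}}.
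$$
\end{prop}

\begin{proof}
Let $q_0=\min\{N^{2/3}\sqrt s,\,c_\eps D\}$, with $c_\eps$ as in Theorem \ref{thm:mom}. We have $2N\ge D\ge1/a_\eps$, so $q_0\ge1/\eps$ if $a_\eps$ is small. As $\gamma\le\frac14$, we can then choose $p\in\mathbb N$ such that $q=\gamma p$ lies between $q_0/(1+\eps)$ and $q_0$. Markov's inequality and Theorem \ref{thm:mom} give
$$
\PP\big[\|X\|>\lambda e^{s^{3/2}/(2p)}\big]\le C_\eps\,\frac n{q^{3/2}}\,e^{-s^{3/2}+(1+\eps)s^{3/2}/3}.
$$
Here $q^{-3/2}\le C_\eps(N^{-1}+D^{-3/2})\le C_\eps\rho$, because $s\ge1$ and $D\ge1$. Moreover,
$$
\frac{s^{3/2}}q\le(1+\eps)\Big(\frac s{N^{2/3}}+\frac{s^{3/2}}{c_\eps D}\Big),
$$
which is at most $\eps$ if $a_\eps$ is small. Since $e^u\le1+(1+\eps)u$ for $0\le u\le\eps$, and $\lambda/p=\tau/q$, we obtain
$$
\lambda e^{s^{3/2}/(2p)}\le\lambda+(1+\eps)\frac{\tau s^{3/2}}{2q}.
$$
Combining the last two displays proves the claim.
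\end{proof}

\subsection{Large deviations}

Larger deviations are reached by enlarging $\sigma_1$ and $\sigma_2$.

\begin{prop}\label{prop:large}
For all $s\ge1$,
$$
\PP\big[\|X\|>\lambda+C_\eps\sigma_*s^{3/4}\big]\le C_\eps\,n\rho\,e^{-(\frac23-\eps)s^{3/2}}.
$$
\end{prop}

\begin{proof}
Put $\sigma_i'=\sigma_i+2a_\eps^{-1/2}\sigma_*s^{3/4}$ for $i=1,2$, and leave $v,\sigma_*$ unchanged. The corresponding parameters satisfy
$$
\tau'\ge\tfrac12\sigma_1'\ge a_\eps^{-1/2}\sigma_*s^{3/4},\qquad s^{3/2}\le a_\eps D',\qquad\rho'\le\rho.
$$
As Proposition \ref{prop:small} only requires upper bounds on the quantities \eqref{eq:par}, it applies with $\sigma_1',\sigma_2'$. It remains to note that each of $\lambda'-\lambda$, $\sigma_*^{4/3}(\tau')^{-1/3}s$, and $\sigma_*^2s^{3/2}/\tau'$ is at most $C_\eps\sigma_*s^{3/4}$, and that $v\le\sigma_*$.
\end{proof}

\subsection{Proofs of the main results}

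\begin{proof}[Proof of Theorem \ref{thm:sharp} and of the displayed bound in Theorem \ref{thm:sym}]
Write
$$
\psi(s):=\min\{\sigma_*^2s^{3/2}/\tau,\ \sigma_*s^{3/4}\}.
$$
We claim that for all $s\ge0$,
\begin{equation}\label{eq:all}
\PP\Big[\|X\|>\lambda+(1+\eps)^2\frac{\tau s}{2N^{2/3}}+C_\eps\psi(s)\Big]\le C_\eps\,n\rho\,e^{-(\frac23-\eps)s^{3/2}}.
\end{equation}
For $s<1$ this is trivial, since $\tau^2\le\sigma_1^2\le nv^2$ implies $n\rho\ge1$. For $1\le s^{3/2}\le a_\eps D$, the minimum in $\psi(s)$ is attained by its first term, and we apply Proposition \ref{prop:small}. For the remaining $s$ we have $\sigma_*s^{3/4}\le a_\eps^{-1/2}\psi(s)$, and we apply Proposition \ref{prop:large}.

The coefficient $\frac12\tau N^{-2/3}$ equals $\frac12v^{4/3}\tau^{-1/3}$ in Model \ref{mod:rect} and $v^{4/3}\sigma^{-1/3}$ in Model \ref{mod:sym}. To conclude, replace $s$ by $s/(1+\eps)^2$ in \eqref{eq:all}, and then $\eps$ by $\eps/3$.
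\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in both models]
Take $\eps=\frac13$ in \eqref{eq:all}. We have $v\le\sigma_*$ and $\rho\le2\sigma_*^2/\tau^2$, while
$$
\psi(s)\le(\sigma_*^2s^{3/2}/\tau)^{1/3}(\sigma_*s^{3/4})^{2/3}=\sigma_*^{4/3}\tau^{-1/3}s.
$$
As $\tau\ge\sigma_1/2$, the first inequality follows on setting $s=ct$. The second follows from Proposition \ref{prop:large} and $\rho\le1$ when $t$ exceeds a universal constant, and is trivial otherwise.
\end{proof}

\end{document}
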